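\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\eps}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\pgw}{\mathrm{PGW}_{\lambda}}
\newcommand{\Lp}{\Lambda_{\mathrm{PGW}}}
\newcommand{\poi}{\mathrm{Poisson}}
\newcommand{\MI}{\mathrm{MI}}

\title[The second-order term for local independent sets]{Local algorithms for independent sets stop at $\log d+\log\log d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest density of a factor of i.i.d.~independent set in the $d$-regular tree is
$(\log d+\log\log d+O(1))/d$. The leading term was found by Rahman and Vir\'ag.

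The lower bound comes from a local algorithm that overtakes the greedy algorithm by repeatedly swapping vertices. The upper bound shows that no local algorithm, of any radius, does better by more than $O(1/d)$. In particular, the threshold for local algorithms agrees to second order with the reconstruction threshold of the hard-core model.

The same formula holds for Poisson-Galton-Watson trees, and hence for local algorithms on sparse Erd\H{o}s-R\'enyi graphs.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

In a local algorithm every vertex of a graph makes its decision by inspecting a ball of bounded radius whose vertices carry independent random labels. On graphs that look locally like a tree, such algorithms are described by factor of i.i.d.~processes on the tree. This paper concerns the largest independent set that can be produced in this way when the degree $d$ is large. We determine its density up to an additive error $O(1/d)$.

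The largest independent set in a random $d$-regular graph has density $(2+o(1))(\log d)/d$ \cite{Bol,FL}. A conjecture of Hatami, Lov\'asz and Szegedy \cite{HLS} implied that local algorithms come arbitrarily close to the optimum. Gamarnik and Sudan \cite{GS} refuted this. Rahman and Vir\'ag \cite{RV} then proved that local algorithms cannot exceed $(1+o(1))(\log d)/d$, and Wein \cite{Wein} extended their bound to low-degree polynomials on Erd\H{o}s-R\'enyi graphs. These theorems leave the $o(1)$ unspecified, and the first-order statement is still the one quoted in recent work \cite{DT}.

In the other direction, greedy algorithms reach density $(\log d+O(1))/d$ \cite{Shearer,LW,GG}. More elaborate algorithms improve the numerical values for particular $d$ \cite{Cso,HW}. We know of no earlier construction that is proved to exceed $(\log d)/d$ by more than $O(1/d)$.

The failure of algorithms near $(\log d)/d$ is usually attributed to a clustering transition among independent sets \cite{COE}. Statistical physics locates this transition at the reconstruction threshold $\alpha_R$ of the hard-core model on the tree. Brightwell and Winkler \cite{BW} and Bhatnagar, Sly and Tetali \cite{BST} proved that
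\[ \log d+\log\log d-\log\log\log d-O(1)\;\le\; d\,\alpha_R\;\le\; \log d+\log\log d+1+o(1). \]
So greedy algorithms stop short of this transition. First-order results cannot tell whether local algorithms reach it, or whether they pass it by finding atypical independent sets. (For hypergraph bicolouring, non-uniform measures on solutions are predicted to postpone clustering \cite{BuS}.)

We prove that the optimal density for local algorithms is
\[ \frac{\log d+\log\log d+O(1)}{d}, \]
both on the $d$-regular tree and on the Poisson-Galton-Watson tree of mean degree $d$. To our knowledge both bounds are new. The lower bound also applies to every $d$-regular graph whose girth is at least a constant times $\log^2 d$. We do not determine the $O(1)$ term.

Here is the heuristic behind the formula. If an independent set has density $L/d$, then a fraction of about $e^{-L}$ of the vertices have no neighbour in it. Greedy algorithms stop when $de^{-L}\approx 1$. However, a fraction $Le^{-L}$ have exactly one neighbour in the set and can be swapped with that neighbour. Each swap makes about $dLe^{-L}$ further swaps possible, and occasionally makes room for an extra vertex. This sustains itself until $dLe^{-L}\approx1$, that is, until $L\approx\log d+\log\log d$. Swaps are a standard device in local search \cite{ARW}, and our lower bound is an analysis of a parallel version.

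The upper bound says that the same count limits every algorithm. When the labels are perturbed, each vertex that joins the set carries entropy $\log d$, and the vertex that it displaces carries entropy $\log L$. On the other hand, the absence of edges between the newcomer and the rest of the set costs $L$. The difficulty lies with vertices that join and leave many times, since they supply entropy again and again but pay only once. We control them by starting from a nearly optimal algorithm and perturbing it on many scales.

\subsection{Organization of the paper}

Section \ref{sec:regular} contains the definitions and the main result, Theorem \ref{thm:main}. In Section \ref{sec:key} we state the key inequality, Theorem \ref{thm:key}, and in Section \ref{sec:upper} we deduce the upper bound from it. Section \ref{sec:keyproof} proves the key inequality. Section \ref{sec:pgw} treats Poisson-Galton-Watson trees. There we analyze the swap algorithm and transfer it to regular trees, which completes the proof of Theorem \ref{thm:main}. Section \ref{sec:conclusion} lists open problems.

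\section{Local independent sets in regular trees} \label{sec:regular}

Let $\T_d$ be the $d$-regular tree, with root $o$ and a fixed neighbour $o'$ of the root. Give the vertices i.i.d.~uniform labels. A process $(Y(v))_{v\in\T_d}$ is a \textbf{factor of i.i.d.}~if $Y(v)$ is a fixed measurable function of the isomorphism class of the labelled tree rooted at $v$. It has \textbf{finite radius} if this function depends only on a ball around $v$. One uniform label encodes countably many independent ones, so we may draw fresh randomness at the vertices whenever we need it.

For a factor of i.i.d.~set $A$ we define its \textbf{mass} by
\[ |A| = d\,\pr{o\in A}. \]
Let $\Lambda(d)$ be the supremum of $|I|$ over factor of i.i.d.~independent sets $I$ in $\T_d$. The supremum is unchanged if we require finite radius; see \cite[Section 2]{RV}.

\begin{thm} \label{thm:main}
There is an absolute constant $C$ such that for every $d\ge3$,
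\[ \big|\Lambda(d)-\log d-\log\log d\big|\le C. \]
The lower bound is achieved by a factor of radius $O(\log^2 d)$.
\end{thm}

A factor of radius $R$ can be run on any $d$-regular graph of girth greater than $2R+3$. Hence every $d$-regular graph of girth at least a suitable constant times $\log^2d$ has a random independent set that contains each vertex with probability at least $(\log d+\log\log d-C)/d$.

It suffices to prove Theorem \ref{thm:main} for large $d$. The upper bound uses one outside result, the \emph{edge-vertex entropy inequality} \cite{BS,Rahman}; see \cite{BGH} for its history. It states that every factor of i.i.d.~process $Y$ on $\T_d$ with finitely many values satisfies
\begin{equation} \label{eqn:ev}
\tfrac d2\, H(Y(o),Y(o'))\ge (d-1)\,H(Y(o)).
\end{equation}
Equivalently, $H(Y(o))\ge\frac d2\MI(Y(o);Y(o'))$, where $\MI$ is mutual information.

Let $\widetilde Y$ be an independent copy of $Y(o)$, and let $\phi$ take values in $[0,\infty]$. The variational formula for relative entropy and the bound $-\log y\ge1-y$ give
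\begin{equation} \label{eqn:dv}
\MI(Y(o);Y(o'))\ge \E{1-e^{-\phi(Y(o),\widetilde Y)}}-\E{\phi(Y(o),Y(o'))}.
\end{equation}
For example, let $Y$ be the indicator of an independent set of mass $L$, and let $\phi$ be $\infty$ at $(1,1)$ and $0$ elsewhere. Then (\ref{eqn:ev}) and (\ref{eqn:dv}) give $L\log(ed/L)\ge L^2/2$. Thus $\Lambda(d)\le2\log d$ for large $d$.

\subsection{Resampling and a choice of scales} \label{sec:scales}

Put $c=1/128$. Let $Q$ be a sufficiently large absolute constant, and let $d$ be large in terms of $Q$. Fix an independent set $I$ of finite radius whose mass $L$ satisfies
\begin{equation} \label{eqn:optimal}
L\ge\Lambda(d)-1/\log d.
\end{equation}
Until the end of Section \ref{sec:keyproof} we assume, for a contradiction, that
\begin{equation} \label{eqn:gamma}
\gamma:=L-\log d-\log L\ge 48Q.
\end{equation}
In particular $\log d\le L\le2\log d$. Once (\ref{eqn:gamma}) is refuted we have $\Lambda(d)\le\log d+\log(2\log d)+48Q+1$, which is the upper bound in Theorem \ref{thm:main}.

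A \textbf{seed} is a family $\xi=(X(v),\sigma(v))_{v\in\T_d}$ of independent uniform variables in $[0,1]$. We write $I(\xi)$ for the set computed from the labels $X$, and we think of $\sigma(v)$ as the time at which $X(v)$ is revealed. Let $\xi|_t$ be the restriction of $\xi$ to $\{v:\sigma(v)\le t\}$.

To \textbf{resample $\xi$ at time $t<1$} is to keep $\xi|_t$ and to draw every other pair afresh from $[0,1]\times(t,1]$. The result is again a seed. Given $\xi|_t$, it is independent of everything constructed before it. The conditional law of a seed given $\xi|_t$ is preserved by resampling at any time $t'\ge t$. This has the following consequence.
\begin{enumerate}
\item[($*$)] Suppose that $\xi'$ is obtained by resampling at time $t$, and that $\zeta$ is obtained from $\xi'$ by further resamplings at times $\ge t$. Then $\zeta|_t=\xi'|_t$, and $\zeta$ and $\xi'$ have the same joint law with everything constructed before $\xi'$.
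\end{enumerate}

Let $x_t(v)=\pr{v\in I(\xi)\mid \xi|_t}$ and $x_t=x_t(o)$. This is a martingale with $x_0=L/d$ and $x_1\in\{0,1\}$. Define
\[ q(t)=d\,\E{x_t(1-x_t)},\qquad \tau(t,N)=d\,\E{x_t(1-Nx_t)_+}. \]
If $\xi'$ is a resampling of $\xi$ at time $t$, then $|I(\xi')\setminus I(\xi)|=q(t)$. The quantity $\tau(t,N)$ measures the mass carried by vertices whose conditional probability is less than about $1/N$.

The function $q$ is nonincreasing. Both $q$ and $\tau$ are continuous, because $x_t=x_{t'}$ unless $\sigma(v)\in(t,t']$ for some $v$ in a fixed finite ball. Since $d$ is large,
\begin{equation} \label{eqn:timezero}
L/2\le q(0)\le L\qquad\text{and}\qquad \tau\big(0,e^{\sqrt{16L}}\big)\ge L/2.
\end{equation}

Let $t_0$ be the first time at which $q(t)\le Q$ or $\tau(t,e^{\sqrt{q(t)}})\le c\,q(t)$. Then $0<t_0<1$. For $j\ge0$ put
\[ q_j=16^j\,q(t_0),\qquad N_j=e^{\sqrt{q_j}}, \]
so that $q_0\ge Q$ and $N_{j+1}=N_j^4$. By continuity, at least one of the following holds:
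\[ \text{(A)}\quad q_0=Q,\qquad\qquad \text{(B)}\quad \tau(t_0,N_0)=cq_0. \]

Let $r$ be the least positive integer with $q_r\ge q(0)$. Then $L/2\le q_r\le16L$. Set $t_r=0$, and for $1\le j<r$ choose $t_j$ with $q(t_j)=q_j$. Then $0=t_r<\dots<t_1<t_0$ and
\begin{equation} \label{eqn:scales}
q(t_j)\le q_j,\qquad \tau(t_j,N_j)\ge cq_j\qquad(1\le j\le r).
\end{equation}
The second inequality follows from the definition of $t_0$ when $j<r$, and from (\ref{eqn:timezero}) when $j=r$.

\subsection{Key inequality for sequences of correlated independent sets} \label{sec:key}

A \textbf{block} is a pair of seeds $(\xi',\xi'')$ in which $\xi''$ is a resampling of $\xi'$ at time $t_0$. Its \textbf{members} are $I'=I(\xi')$ and $I''=I(\xi'')$. We write $V=I'\cup I''$, and we say that a vertex lies in the block if it lies in $V$.

Call $v$ \textbf{light} for the block if $x_{t_0}(v)\le\delta:=1/(2N_0)$, where $x_{t_0}$ is computed from $\xi'$. The mass of light vertices in each member is
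\begin{equation} \label{eqn:theta}
\theta:=d\,\E{x_{t_0};\,x_{t_0}\le\delta}\le2\tau(t_0,N_0),\qquad\text{so $\theta\le2cq_0$ in case (B).}
\end{equation}
Let $S'$ and $S''$ be the sets of non-light vertices of $I'\setminus I''$ and of $I''\setminus I'$. The \textbf{state} $W(v)$ records which of the following six sets contains $v$:
\[ \T_d\setminus V,\quad I'\cap I'',\quad S',\quad S'',\quad (I'\setminus I'')\setminus S',\quad (I''\setminus I')\setminus S''. \]
For two states $w,\tilde w$ define $\phi_0(w,\tilde w)=\infty$ if both are part of $I'$ or both are part of $I''$. Define $\phi_0=\log2$ if one is $S'$ and the other is $S''$, and $\phi_0=0$ otherwise. Let $\psi=1-e^{-\phi_0}$, which takes the values $1$, $1/2$ and $0$ respectively.

To \textbf{branch} from a block at time $t\le t_0$ is to resample its first seed at time $t$ and to use the result as the first seed of a new block.

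We will build a finite sequence of blocks, grouped into nested intervals called \textbf{runs}. Each run has a level in $\{1,\dots,r\}$, and its first block is its \textbf{leader}. The first block of the sequence opens the only run of level $r$. At every moment there is one open run of each level $j,j+1,\dots,r$, for some $j$. We may then either close the run of level $j$ or make a \textbf{step of level $j$}, which appends a block to all open runs. The rules are as follows.
\begin{enumerate}
\item[(R1)] The new block branches from the leader of the open run of level $j$. It does so at time $t_j$ if $j\ge2$, and at a time of our choice in $[t_1,t_0]$ if $j=1$.
\item[(R2)] If $j\ge2$ and the first member of the new block has mass at least $cq_j/2$ outside all earlier blocks, then the new block may open a run of level $j-1$.
\item[(R3)] A run of level $j$ contains at most $N_j/2$ blocks.
\end{enumerate}
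Our choices will depend only on masses, which are deterministic numbers. So the states $(W_1,\dots,W_n)$ of the blocks form a factor of i.i.d.~process with finitely many values. All seeds in a run of level $j$ arise from the first seed of its leader by resamplings at times $\ge t_j$.

Let $(\widetilde W_i)$ be an independent copy of the sequence $(W_i(o))$. Let $\iota$ be the first index $i$, if any, at which neither $W_i(o)$ nor $\widetilde W_i$ is the state $\T_d\setminus V$. The \textbf{score} of block $i$ is
\begin{equation} \label{eqn:score}
\begin{split}
\Delta_i={}& d\,H\big(W_i(o)\mid W_1(o),\dots,W_{i-1}(o)\big)+\frac{d^2}2\,\E{\phi_0(W_i(o),W_i(o'))}\\
&-\frac{d^2}2\,\E{\psi(W_i(o),\widetilde W_i);\ \iota=i}.
\end{split}
\end{equation}
Roughly, this is the entropy that the block adds minus the cost of the new non-edges that it forces. It does not depend on later blocks.

Consider a step of level $j$ that appends a block with members $I',I''$. Let $U$ be the union of the earlier blocks in the open run of level $j$. Split the mass of $V\setminus U$ as
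\[ |V\setminus U|=a+b, \]
where $a$ is the mass of vertices that lie in no earlier block at all. Thus $b$ is the mass of vertices that return from before the run.

\begin{thm} \label{thm:key}
Every sequence of blocks obeying {\rm(R1)--(R3)} satisfies $\sum_i\Delta_i\ge0$ and $\Delta_1\le3L^2$. A block appended by a step of level $j$ has score
\begin{equation} \label{eqn:key}
\Delta\le-\gamma a+a(a+b)-4cq_j\,b+10q_j^{3/2}.
\end{equation}
In case {\rm(B)} we may subtract $\frac{q_0}4(a-4cq_0)$ from the right side of {\rm(\ref{eqn:key})}.
\end{thm}

The three gains have distinct sources. New vertices lose $\gamma$ each, as in the heuristic of the introduction. Vertices that return after a long absence must avoid everything that has arrived in the meantime. In case (B) the two members of a block span few edges, so a new vertex has to avoid noticeably more than $L$ of mass.

\paragraph{\textbf{Relation to earlier approaches}}
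Correlating copies of an algorithm by resampling labels is the method of \cite{GS,RV}. Rahman and Vir\'ag use many exchangeable copies at a single correlation. Wein \cite{Wein} chooses copies one after another so that each brings a prescribed number of new vertices, and we borrow this idea. Trees of correlated copies appear in the branching overlap gap property of Huang and Sellke \cite{HS}. The further ingredients here are the adaptive choice of the tree, the blocks with two members, and the use of the near-optimality (\ref{eqn:optimal}). The last enters through the exchange argument behind Hajnal's lemma on unions and intersections of maximum independent sets \cite{Hajnal}.

\subsection{Proof of the upper bound from Theorem \ref{thm:key}} \label{sec:upper}

We construct a sequence with negative total score. First we record two facts about a step of level $j$. Let $\xi^0$ be the first seed of the leader of the open run of level $j$, and let $I^0=I(\xi^0)$.

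By ($*$), each member of the new block is distributed as a resampling of $\xi^0$ at a time $t\ge t_j$. Hence
\begin{equation} \label{eqn:close}
|I'\triangle I^0|=|I''\triangle I^0|=2q(t)\le2q_j,\qquad a+b\le 2q(t)\le2q_j.
\end{equation}
By (\ref{eqn:key}), the score of the step is therefore at most $5q_j^2$.

Next, $U$ is a union of at most $N_j$ members. Given $\xi^0|_{t_j}$, each of them contains $o$ with probability $x_{t_j}$. If the step is made at time $t_j$, then $I'$ is conditionally independent of them. A union bound and (\ref{eqn:scales}) give
\begin{equation} \label{eqn:new}
|I'\setminus U|\ge\tau(t_j,N_j)\ge cq_j\qquad\text{for a step at time $t_j$.}
\end{equation}

\medskip
\noindent\textbf{Claim.} \emph{A run of level $j$ that has just been opened can be completed, using at most $N_j/2$ blocks in all, so that the scores of its blocks sum to at most $-1$.}
\medskip

For $j=r$ the claim contradicts Theorem \ref{thm:key}, and this refutes (\ref{eqn:gamma}). We prove it by induction on $j$. The leader has score at most $5q_{j+1}^2$; for $j=r$ this holds because $q_{r+1}\ge8L$. So it suffices that the remaining blocks have total score at most $-B_j$, where $B_j=\lceil5q_{j+1}^2\rceil+1$.

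\paragraph{\textbf{Level 1, case (A)}}
Make $B_1$ steps at time $t_1$. Here $\gamma\ge48Q=3q_1$, and $cq_1\le a+b\le2q_1$ by (\ref{eqn:close}) and (\ref{eqn:new}). Each step therefore has
\[ \Delta\le-q_1a-4cq_1b+10q_1^{3/2}\le-4c^2q_1^2+10q_1^{3/2}\le-1. \]
Also $B_1+1\le N_1/2$, since $Q$ is large.

\paragraph{\textbf{Level 1, case (B)}}
Before each step, let $g(t)$ be the value that $|V\setminus U|$ would have if we branched at time $t\in[t_1,t_0]$. Only the seeds on a finite ball matter, and their joint law is continuous in $t$ in total variation. So $g$ is continuous. By (\ref{eqn:new}), $g(t_1)\ge cq_1=q_0/8$.

If $g(t_0)\le q_0/8$, branch at a time $t$ with $g(t)=q_0/8$ and call the step \emph{good}. Since $a+b=q_0/8$ and $4cq_1=q_0/2$, Theorem \ref{thm:key} gives
\begin{align*}
\Delta&\le\frac{q_0}8a-\frac{q_0}2b-\frac{q_0}4(a-4cq_0)+10q_1^{3/2}\\
&\le-\frac{q_0}8(a+b)+cq_0^2+10q_1^{3/2}=-\frac{q_0^2}{128}+10q_1^{3/2}\le-1.
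\end{align*}

If $g(t_0)>q_0/8$, branch at time $t_0$ and call the step \emph{bad}. The new block then has the same light vertices as the leader. By (\ref{eqn:theta}), the non-light part of $V\setminus U$ has mass at least $q_0/8-4cq_0\ge1$. These parts are disjoint for different bad steps. They all lie among the vertices outside $I^0$ that are not light for the leader, and those vertices have mass
\[ d\,\E{1-x_{t_0};\,x_{t_0}>\delta}\le q_0/\delta=2N_0q_0. \]
So there are at most $2N_0q_0$ bad steps, each of score at most $5q_1^2$.

It follows that the total score of the steps reaches $-B_1$ after at most $B_1+2N_0q_0(1+5q_1^2)+1$ of them. This number is less than $N_1/2-1$, because $N_1=N_0^4$ and $Q$ is large.

\paragraph{\textbf{Level $j\ge2$}}
Make $B_j$ steps of level $j$. After each one there are two possibilities.

Suppose that $I'$ has mass at least $cq_j/2$ outside all earlier blocks. Then we open a run of level $j-1$, complete it by the induction hypothesis, and close it. Its blocks, including its leader, have total score at most $-1$.

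Suppose instead that this mass is less than $cq_j/2$. By ($*$) the same is true of $I''$, so $a\le cq_j$. By (\ref{eqn:new}) we have $b\ge cq_j/2$. Hence the new block itself has score
\[ \Delta\le a^2-b(4cq_j-a)+10q_j^{3/2}\le-\tfrac12c^2q_j^2+10q_j^{3/2}\le-1. \]

In total the run has at most $1+B_jN_{j-1}/2\le N_j/2$ blocks. Thus (R3) holds throughout the construction, and the claim follows. \qed

\section{Entropy against non-edges: proof of Theorem \ref{thm:key}} \label{sec:keyproof}

We first check that the total score is nonnegative. Apply (\ref{eqn:ev}) and (\ref{eqn:dv}) to $Y=(W_1,\dots,W_n)$, with $\phi$ equal to the sum of $\phi_0$ over the $n$ coordinates. We get
\[ d\,H(Y(o))+\frac{d^2}2\E{\phi(Y(o),Y(o'))}-\frac{d^2}2\E{1-e^{-\phi(Y(o),\widetilde Y)}}\ge0. \]
On $\{\iota=i\}$ we have $1-e^{-\phi(Y(o),\widetilde Y)}\ge\psi(W_i(o),\widetilde W_i)$. So the chain rule for entropy gives $\sum_i\Delta_i\ge0$.

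It remains to estimate the three terms of (\ref{eqn:score}). We write $h$ for the binary entropy function, and we use $h(p)\le p\log(e/p)$.

\subsection{Edges between the members of a block}

\begin{lem} \label{lem:cross}
Every block satisfies $\frac{d^2}2\E{\phi_0(W(o),W(o'))}\le4q_0(\sqrt{q_0}+2)$.
\end{lem}

\begin{proof}
The members are independent sets, so the left side equals $(\log2)\,d^2\,\pr{o\in S',\,o'\in S''}$. Let $\F$ be generated by $\xi'|_{t_0}$. Write $x(v)=x_{t_0}(v)$ and $M=\{v:\delta<x(v)<1-\delta\}$. Since $x(o)+x(o')\le1$, two adjacent non-light vertices both lie in $M$. The members are conditionally independent given $\F$, so
\[ \pr{o\in S',\,o'\in S''}\le\E{x(o)x(o');\ o,o'\in M}. \]

Let $Z^1,\dots,Z^k$ be the indicators of $I(\xi^i)\cap M$, where the $\xi^i$ are independent resamplings of $\xi'$ at time $t_0$. We use the following fact: if $A^1,\dots,A^k$ take values in a fixed finite set and are i.i.d.~given $\F$, then
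\[ H(A^1,\dots,A^k)=kH(A^1\mid\F)+O(\log k). \]
Indeed, the sequence depends on $\F$ only through its empirical distribution, which takes polynomially many values. Apply (\ref{eqn:ev}) to $(Z^1,\dots,Z^k)$, divide by $k$, and let $k\to\infty$. This gives
\[ H(Z^1(o)\mid\F)\ge\tfrac d2\,\MI(Z^1(o);Z^1(o')\mid\F). \]
The variables $Z^1(o)$ and $Z^1(o')$ are never both $1$. Using (\ref{eqn:dv}) conditionally on $\F$, we obtain
\[ d^2\,\E{x(o)x(o');\ o,o'\in M}\le2d\,\E{h(x(o));\ o\in M}. \]
For $\delta<x<1-\delta$ we have $h(x)\le2x(1-x)\log(e/\delta)$. So the right side is at most $4q_0\log(e/\delta)\le4q_0(\sqrt{q_0}+2)$.
\end{proof}

For the first block, $d\,H(W_1(o))\le|V|\log(5ed/|V|)\le2L\log d\le2L^2$. Since $q_0\le L$, Lemma \ref{lem:cross} gives $\Delta_1\le3L^2$.

\subsection{The entropy of a step}

From now on fix a step of level $j$, with members $I',I''$ and state $W$. For $j\le k\le r$, let $U_k$ and $R_k$ be the union and the intersection of all earlier members in the open run of level $k$. Then
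\[ R_r\subset\dots\subset R_j\subset I^0\subset U_j\subset\dots\subset U_r. \]
Given the data up to time $t_k$, which is common to the run, each of its at most $N_k$ members contains $o$ with probability $x_{t_k}$. Hence
\begin{equation} \label{eqn:uncertain}
|U_k\setminus R_k|\le N_k\,d\,\E{\min(x_{t_k},1-x_{t_k})}\le2N_kq_k.
\end{equation}
For $j<k\le r$ let $b_k=|V\cap(U_k\setminus U_{k-1})|$. Then $b=\sum_{k=j+1}^rb_k$ and $a=|V\setminus U_r|$.

The next lemma is the only place where near-optimality is used. It says that no more mass leaves for the first time than arrives for the first time.

\begin{lem} \label{lem:exchange}
For $j\le k\le r$ we have $|R_k\setminus(I'\cap I'')|\le|V\setminus U_k|+2/\log d$.
\end{lem}

\begin{proof}
Let $A$ be a factor of i.i.d.~independent set, let $\partial A$ be the set of its neighbours, and let $J$ be $I'$ or $I''$. The set $A\cup(J\setminus\partial A)$ is independent and has mass $L-|J\cap\partial A|+|A\setminus J|$. By (\ref{eqn:optimal}),
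\[ |A\setminus J|\le|J\cap\partial A|+1/\log d. \]
Take $A=R_k$ and $J=I'$. No vertex of $U_k$ has a neighbour in $R_k$, so $|R_k\setminus I'|\le|I'\setminus U_k|+1/\log d$. Similarly, $A=R_k\cap I'$ and $J=I''$ give
\[ |(R_k\cap I')\setminus I''|\le|I''\setminus(U_k\cup I')|+1/\log d. \]
Add the two inequalities.
\end{proof}

\begin{lem} \label{lem:entropy}
The first term of {\rm(\ref{eqn:score})} is at most
\[ a(\log d+\log L)+4\sum_{k=j+1}^r\sqrt{q_k}\,b_k+9q_j^{3/2}. \]
\end{lem}

\begin{proof}
Say that a vertex \emph{changes} if it lies in $(I'\triangle I^0)\cup(I''\triangle I^0)$. By (\ref{eqn:close}) the changing vertices have mass at most $4q_j$. Let $\chi$ be the indicator that $o$ changes, and let the \emph{past} be the list of states of $o$ in earlier blocks. If $\chi=0$, then the past determines $W(o)$. If $\chi=1$, there are at most five possibilities.

For all $p$ and all $\pi>0$ we have $h(p)\le p\log(1/\pi)+\pi$. So for any positive function $\pi$ of the past,
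\begin{equation} \label{eqn:code}
d\,H(W(o)\mid\text{past})\le d\,\E{\chi\log(1/\pi)}+d\,\E{\pi}+4q_j\log5.
\end{equation}
We choose $\pi$ according to the following partition of $\T_d$, in which $j<k\le r$. The last column gives the mass of changing vertices in each class, and it defines $z_k$ and $z_{r+1}$.
\[
\begin{array}{c|c|c}
\text{class}&\pi&\text{changing mass}\\ \hline
\T_d\setminus U_r&1/d&a\\
U_k\setminus U_{k-1}&N_k^{-2}&b_k\\
U_j\setminus R_j&N_j^{-2}&\text{at most }4q_j\\
R_{k-1}\setminus R_k&\max(N_k^{-2},1/L)&z_k\\
R_r&1/L&z_{r+1}
\end{array}
\]
The two classes with index $k$ are disjoint subsets of $U_k\setminus R_k$. By (\ref{eqn:uncertain}) and $|R_j|\le L$,
\[ d\,\E{\pi}\le1+1+\sum_{k=j}^r2q_k/N_k\le3. \]
The first three rows contribute at most $a\log d+2\sum_{k=j+1}^r\sqrt{q_k}\,b_k+8q_j^{3/2}$ to $d\,\E{\chi\log(1/\pi)}$.

The last two rows contribute $\sum_{k=j+1}^{r+1}\beta_kz_k$, where $\beta_k=\min(2\sqrt{q_k},\log L)$ for $k\le r$ and $\beta_{r+1}=\log L$. Put $b_{r+1}=a$. Lemma \ref{lem:exchange} says that
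\[ \sum_{m>k}z_m\le\sum_{m>k}b_m+2/\log d\qquad(j\le k\le r). \]
The $\beta_k$ are nonnegative and nondecreasing. Summation by parts therefore gives
\[ \sum_{k=j+1}^{r+1}\beta_kz_k\le\sum_{k=j+1}^{r+1}\beta_kb_k+\frac{2\log L}{\log d}\le a\log L+2\sum_{k=j+1}^r\sqrt{q_k}\,b_k+2. \]
Substitute these bounds into (\ref{eqn:code}), and use $4q_j\log5+5\le q_j^{3/2}$.
\end{proof}

\subsection{The cost of the new non-edges}

Let $s=|S'|=|S''|$. Since $|I'\setminus I''|=q_0$, we have $q_0-\theta\le s\le q_0$.

\begin{lem} \label{lem:pairs}
The quantity subtracted in {\rm(\ref{eqn:score})} is at least
\[ aL-\frac{a^2}2+\frac s2(a-2\theta)_++\sum_{k=j+1}^rb_k\Big(\frac{cq_k}2-a\Big). \]
\end{lem}

\begin{proof}
Think of the two independent sequences of states as belonging to two independent vertices $u$ and $\tilde u$. We list disjoint events on which the new block is the first to contain both vertices, and we add their contributions to $\frac{d^2}2\E{\psi}$.

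The first event is that both vertices lie in $V$ and at least one lies outside $U_r$. For each of the five states $w$ inside $V$ we have $d\,\mathbb{E}[\psi(w,\widetilde W)]\ge L$. For $w=S'$ or $S''$ this expectation equals $L+s/2$. For $w=I'\cap I''$ it equals $|V|=L+q_0\ge L+s/2$. The two remaining states have total mass at most $2\theta$. By symmetry and inclusion-exclusion, the first event contributes at least
\[ aL+\frac s2(a-2\theta)_+-\frac{a^2}2. \]

Now fix $j<k\le r$. Consider the event that
\begin{itemize}
\item $u\in V\cap(U_k\setminus U_{k-1})$, and $\tilde u$ lies in a member of the new block that contains $u$;
\item $\tilde u\in U_{k-1}$, and $\tilde u$ lies in no block preceding the open run of level $k-1$.
\end{itemize}
Here $u$ is absent from all earlier blocks inside that run, and $\tilde u$ is absent from all blocks before it. So the new block is the first to contain both, and $\psi=1$.

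By (R2) and ($*$), each of $I'$ and $I''$ has mass at least $cq_k/2$ outside the blocks that precede the run. The part of this mass that is not in $U_{k-1}$ lies outside $U_r$, so it is at most $a$. Hence the event, together with its mirror image under $u\leftrightarrow\tilde u$, contributes at least $b_k(cq_k/2-a)$.

These events are disjoint from the first one, because both vertices lie in $U_r$. They are also disjoint from one another and from their mirror images. Indeed, $k$ is the least index for which $U_k$ contains both vertices, and $u$ is the vertex that is not in $U_{k-1}$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:key}}

Since $q_0\le q_j/16$, the bound in Lemma \ref{lem:cross} is at most $q_j^{3/2}$. Lemmas \ref{lem:cross}, \ref{lem:entropy} and \ref{lem:pairs} now give
\[ \Delta\le-\gamma a+\frac{a^2}2+ab-\sum_{k=j+1}^rb_k\Big(\frac{cq_k}2-4\sqrt{q_k}\Big)-\frac s2(a-2\theta)_++10q_j^{3/2}. \]
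For $k>j$ we have $cq_k/2-4\sqrt{q_k}\ge cq_k/4\ge4cq_j$, since $Q$ is large. This proves (\ref{eqn:key}). In case (B), (\ref{eqn:theta}) gives $2\theta\le4cq_0$ and $s\ge q_0/2$. Therefore $\frac s2(a-2\theta)_+\ge\frac{q_0}4(a-4cq_0)$, which proves the last assertion. \qed

\section{Local independent sets in Erd\H{o}s-R\'enyi graphs} \label{sec:pgw}

Let $\pgw$ be the Galton-Watson tree with $\poi(\lm)$ offspring and root $o$. It is the local weak limit of the Erd\H{o}s-R\'enyi graph of average degree $\lm$. As in \cite{RV}, a local independent set in $\pgw$ is given by a measurable function of the isomorphism class of the labelled ball of some fixed radius. Such a function may use the shape of the tree as well as the labels. On $\pgw$ we define mass by $|A|=\lm\,\pr{o\in A}$, and we let $\Lp(\lm)$ be the supremum of the masses of local independent sets.

\begin{thm} \label{thm:pgw}
There is an absolute constant $C$ such that for every $\lm\ge3$,
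\[ \big|\Lp(\lm)-\log\lm-\log\log\lm\big|\le C. \]
The lower bound is achieved by a factor of radius $O(\log^2\lm)$.
\end{thm}

We prove the lower bound directly. A single coupling then carries it to $\T_d$, and also carries the upper bound from $\T_d$ to $\pgw$. We may assume that $\lm$ is large.

\subsection{The swap algorithm} \label{sec:swap}

Give each vertex independent uniform labels $X_0(v),X_1(v),\dots$. We construct independent sets $I_0=\emptyset,I_1,I_2,\dots$. Write
\[ L_t=|I_t|,\qquad p_t=\frac{e^{L_t}}{\lm(1+L_t)}. \]
These are deterministic numbers. Round $t$ proceeds as follows.
\begin{enumerate}
\item A vertex $v$ is \textbf{called} if $X_t(v)\le p_t$ and $v$ has at most one neighbour in $I_t$.
\item A vertex is \textbf{active} if it is called in this round and was never called before.
\item An active vertex with no active neighbour \textbf{enters}. We obtain $I_{t+1}$ from $I_t$ by adding the entering vertices and removing their neighbours.
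\end{enumerate}
Each $I_t$ is an independent set of radius $O(t)$, and no vertex enters twice. We stop at the first $T$ with $p_T>1/(2K)$, where $K\ge1$ is an absolute constant specified below.

\begin{lem} \label{lem:swap}
The algorithm stops after $T=O(\log^2\lm)$ rounds, and $L_T\ge\log\lm+\log\log\lm-O(1)$.
\end{lem}

\begin{proof}
\emph{Removing the root.} Run the algorithm, with the same numbers $p_t$, separately in the subtrees of the children of $o$. Call this the cavity process. The children have i.i.d.~histories in the cavity process, each distributed as the history of the root of $\pgw$. By Poisson thinning, the numbers of children with histories in disjoint sets are independent Poisson variables, whose means are the masses of those sets.

The root has no influence on other vertices until it is first called. So the cavity process agrees with the true one up to and including the choice of active vertices in that round.

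For $i=0,1$ let $\C_t^i$ be the event that $X_t(o)\le p_t$ and exactly $i$ children belong to $I_t$ in the cavity process. Let $\C_t=\C_t^0\cup\C_t^1$. The root is active in round $t$ exactly when $\C_t$ occurs and no earlier $\C_s$ does. By the choice of $p_t$,
\[ \lm\,\pr{\C_t^0}=\frac1{1+L_t},\qquad\lm\,\pr{\C_t^1}=\frac{L_t}{1+L_t}. \]
In particular, the vertices active in round $t$ have mass at most $1$. These vertices lie in none of $I_0,\dots,I_t$. So the number of children active in round $t$ of the cavity process is independent of $\C_0,\dots,\C_t$, and it is zero with probability at least $1/e$.

For $s\le t$ put $z_{s,t}=|I_s\setminus I_t|$ and $w_{s,t}=|I_t\setminus I_s|$. If $s<t$, then $\C_s$ requires that $X_s(o)\le p_s$ and that at most one child lies in $I_s\setminus I_t$. These requirements are independent of $\C_t^i$. Hence
\[ \sum_{s<t}\pr{\C_s\mid\C_t^i}\le\eps_t:=\sum_{s<t}p_s(1+z_{s,t})e^{-z_{s,t}}. \]

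\emph{One round.} Suppose that $\eps_t\le1/2$, and put $\beta=1/(2e)$. By the above, the entering vertices with exactly $i$ neighbours in $I_t$ have mass at least $\beta\lm\,\pr{\C_t^i}$. So the total entering mass lies between $\beta$ and $1$. The entering vertices with no neighbour in $I_t$ have mass at least $\beta/(1+L_t)$.

The tree $\pgw$ satisfies the mass transport principle \cite{AL}. Each entering vertex removes at most one vertex. So for $A=I_t$ or $A=I_t\setminus I_s$, the mass removed from $A$ is at most the mass of entering vertices that have a neighbour in $A$. Taking $A=I_t$ gives
\begin{equation} \label{eqn:growth}
L_t+\frac\beta{1+L_t}\le L_{t+1}\le L_t+1.
\end{equation}
The entering vertices with a neighbour in $A$ have mass at most $\lm p_t|A|e^{-L_t}=|A|/(1+L_t)$. Taking $A=I_t\setminus I_s$, and recalling that no vertex enters twice, we get
\begin{equation} \label{eqn:turnover}
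w_{s,t+1}\ge w_{s,t}\Big(1-\frac1{1+L_t}\Big)+\beta\qquad(s\le t).
\end{equation}

\emph{The induction.} Assume that (\ref{eqn:growth}) and (\ref{eqn:turnover}) hold in all rounds before $t$. We show that $\eps_t\le Kp_t$.

By (\ref{eqn:growth}), the quantity $(1+L_u)^2$ grows by at least $2\beta$ in each round $u<t$. Hence
\begin{equation} \label{eqn:rounds}
t\le e(1+L_t)^2.
\end{equation}
Next, suppose that $w_{s,u}\ge\beta m/2$ with $m=\min(u-s,L_u)$. Then (\ref{eqn:turnover}) gives $w_{s,u+1}\ge\beta(m+1)/2$. Since $L_{u+1}\le L_u+1$, induction on $u$ yields
\begin{equation} \label{eqn:memory}
w_{s,t}\ge\frac\beta2\min(t-s,L_t).
\end{equation}

Abbreviate $z=z_{s,t}$ and $w=w_{s,t}$. We have $L_s-z=L_t-w$ and $L_s\le L_t$. So $z\le w$ and $1+L_t\le(1+L_s)(1+w)$. Consequently
\[ p_s(1+z)e^{-z}=p_t\,\frac{1+L_t}{1+L_s}\,(1+z)e^{-w}\le p_t(1+w)^2e^{-w}\le4p_te^{-w/2}. \]
Sum over $s$, using (\ref{eqn:rounds}) and (\ref{eqn:memory}):
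\[ \eps_t\le4p_t\Big(\sum_{m\ge1}e^{-\beta m/4}+e(1+L_t)^2e^{-\beta L_t/4}\Big)\le Kp_t. \]
The bracket is bounded by an absolute constant, and this defines $K$.

Thus $\eps_t\le1/2$ in every round that the algorithm performs. In those rounds $p_t\le1$, so $L_t=O(\log\lm)$. By (\ref{eqn:rounds}) the algorithm stops after $O(\log^2\lm)$ rounds. The stopping condition reads
\[ L_T>\log\lm+\log(1+L_T)-\log(2K). \]
This gives first $L_T\ge\log\lm-O(1)$, and then the stated bound.
\end{proof}

\subsection{From Poisson-Galton-Watson trees to regular trees} \label{sec:transfer}

Rahman and Vir\'ag \cite{RV} transfer independent sets from $\T_d$ to $\pgw$ by deleting edges and attaching auxiliary trees. We need a transfer in the opposite direction.

\begin{lem} \label{lem:transfer}
Suppose that $\lm^{2/3}\le d-\lm\le2\lm^{2/3}$. Then, as $\lm\to\infty$,
\[ \Lambda(d)\ge\min\big(\Lp(\lm),\,3\log d\big)-o(1). \]
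The construction increases the radius by a bounded amount.
\end{lem}

\begin{proof}
Take a local independent set in $\pgw$ of density $\rho$. By thinning it we may assume that $\lm\rho\le3\log d$. Let $(\pi_k)$ be the $\poi(\lm)$ distribution and $F$ its distribution function. Put $\eta=2\exp(-\lm^{1/3}/3)$. By the Chernoff bound, a $\poi(\lm)$ variable differs from $\lm$ by $\lm^{2/3}$ or more with probability at most $\eta$.

We simulate $\pgw$ on $\T_d$. The construction uses independent randomness on half-edges. A factor can provide this, since each vertex can hand out its own labels to its half-edges in the order given by auxiliary labels of its neighbours.

Each vertex $v$ draws $D_v$ from $\pi$ conditioned on $\{0,\dots,d\}$. It declares a uniformly random set of $D_v$ of its half-edges \emph{open}, and the others \emph{closed}. We keep an edge if both its halves are open. A given half-edge is open with probability
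\[ p=\kappa F(d-1),\qquad\text{where}\quad\kappa=\frac\lm{dF(d)}<1. \]
Given that it is open, the number of other open half-edges at the same vertex has law $\mu_k=\pi_k/F(d-1)$, $0\le k<d$.

Since $p\mu_k=\kappa\pi_k\le\pi_k$, there is a probability distribution $\nu$ with $p\mu+(1-p)\nu=\pi$. For $k<d$ we have $\nu_k=\pi_k(1-\kappa)/(1-p)\le\pi_k$. Also $1-p\ge1/d$. So the total variation distance between $\nu$ and $\pi$ is at most $\sum_{k\ge d}\nu_k\le d\eta$.

To each open half-edge whose other half is closed, attach an auxiliary vertex. Give it a $\nu$-distributed number of children, each the root of an independent copy of $\pgw$. The vertex beyond an open half-edge now has offspring law $p\mu+(1-p)\nu=\pi$. By induction on the depth, the whole subtree beyond an open half-edge is distributed as $\pgw$. So the component of $o$ is $\pgw$ conditioned on the root having degree at most $d$.

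Apply the given factor to the components, using fresh labels. Let $J$ be the set of selected vertices of $\T_d$. Then $|\pr{o\in J}-\rho|\le\eta$, and no kept edge has both ends in $J$. Remove from $J$ every vertex that has a closed half-edge pointing to a vertex of $J$. What remains is an independent set in $\T_d$.

To bound the loss, condition on the half-edge from $o$ to $o'$ being closed. The components of $o$ and $o'$ are then independent. The conditioning affects the component of $o'$ only by replacing $\pi$ with $\nu$ at one vertex at most. So $o'\in J$ has conditional probability at most $\rho+(d+1)\eta$. Summing over the neighbours of $o$, we see that $o$ is removed with probability at most
\[ \E{d-D_o;\ o\in J}\,\big(\rho+(d+1)\eta\big)\le\big(3\lm^{2/3}(\rho+\eta)+2d\eta\big)\big(\rho+(d+1)\eta\big). \]
This is $O(d^{-4/3}\log^2d)=o(1/d)$. The resulting independent set has mass at least $d\rho-o(1)\ge\lm\rho-o(1)$.
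\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:pgw}]
The upper bound in Theorem \ref{thm:main} was proved in Sections \ref{sec:regular} and \ref{sec:keyproof}. The lower bound in Theorem \ref{thm:pgw} is Lemma \ref{lem:swap}.

Given $d$, choose $\lm$ with $\lm+\lm^{2/3}=d$. Then $\log\lm=\log d-o(1)$, so Lemmas \ref{lem:swap} and \ref{lem:transfer} give the lower bound in Theorem \ref{thm:main}.

Given $\lm$, choose $d=\lceil\lm+\lm^{2/3}\rceil$. Since $\Lambda(d)\le2\log d$, Lemma \ref{lem:transfer} gives $\Lp(\lm)\le\Lambda(d)+o(1)$. This yields the upper bound in Theorem \ref{thm:pgw}.
\end{proof}

\section{Concluding remarks} \label{sec:conclusion}

Theorem \ref{thm:main} leaves open whether $\Lambda(d)-\log d-\log\log d$ converges, and if so to what. We have not optimized either constant, and the two proofs give values that are far apart. Together with \cite{BW,BST}, the theorem shows that
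\[ -O(1)\le\Lambda(d)-d\,\alpha_R\le\log\log\log d+O(1). \]
It would be interesting to know whether local algorithms pass the reconstruction threshold for large $d$.

Our upper bound does not cover low-degree polynomials, for which the first-order bound is known \cite{Wein}. Lemma \ref{lem:exchange} compares independent sets in one and the same graph, whereas arguments for low-degree polynomials resample the edges. Does the second-order bound hold for that class as well?

Finally, the reconstruction threshold for proper $k$-colourings has the analogous form $k(\log k+\log\log k+O(1))$; see the discussion in \cite{BST}. Is this also, to the same precision, the largest degree $d$ for which $\T_d$ has a factor of i.i.d.~proper $k$-colouring?

\end{document}
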